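\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\ind}{\mathrm{index}\,}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\half}{\tfrac12}

\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remark:}}{\end{trivlist}}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof: }}{\hfill$\blacksquare$\end{trivlist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title{Associative torus fibrations on compact $G_2$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\textbf{Abstract}}
Let $M$ be Joyce's first compact manifold with holonomy $G_2$. We prove that, for a $16$--parameter family of torsion--free $G_2$--structures, $M$ is the union of three open sets each of which is fibred by associative $3$--tori. Each set can be made to carry an arbitrarily large proportion of the volume. On a free quotient of $M$ these structures fill an open subset of the moduli space, so associatives need not be isolated for a generic metric with holonomy $G_2$. The tori persist because a coassociative fixed point set raises the index of their deformation problem from $0$ to $4$. We derive this from the boundary problem of Gayet and Witt.

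\section{Introduction}
Associative submanifolds are the three--dimensional calibrated submanifolds of a manifold with holonomy $G_2$~\cite{hl}. They are often compared with holomorphic curves and special lagrangians, but they are much harder to move. McLean~\cite{mc} identified their infinitesimal deformations with the kernel of a Dirac operator, and on a closed $3$--manifold this operator has index zero. One therefore expects associatives to be isolated, and the proposals to count them~\cite{ds},~\cite{jo18} rest on this expectation. Gayet~\cite{ga} obtained rigidity by perturbing the $3$--form among closed $G_2$--structures, which in general destroys the holonomy condition. In compact manifolds with holonomy $G_2$, associatives have been found as fixed point sets~\cite{jo00} and by gluing~\cite{chnp},~\cite{be},~\cite{dpw}.

\bigskip

String theory asks for the opposite behaviour. Following Strominger, Yau and Zaslow~\cite{syz}, Acharya~\cite{ac} proposed to explain mirror symmetry for Joyce's manifolds by dualising a fibration by associative $3$--tori. Braun and Del Zotto~\cite{bdz} made a similar proposal for twisted connected sums. On a flat orbifold $T^7/\Gamma$ the tori are plain to see. However, each has a four--dimensional obstruction space, so there is no evident reason for the family to survive the resolution. Gukov, Yau and Zaslow~\cite{gyz} turned to coassociative fibrations, and Englebert~\cite{en} has since constructed such fibrations. For Calabi--Yau manifolds, much of the progress concerns the weak form of the conjecture, which asks for a fibration on an open set of almost full volume~\cite{li}. For associatives even this has remained open. To our knowledge, no compact manifold with holonomy $G_2$ was known in which a continuous family of compact associatives sweeps out an open set. Nor was it known whether associatives are isolated for a generic torsion--free structure.

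\bigskip

In this paper we answer both questions. Let $M$ be the simply--connected manifold with $b^2=12$ and $b^3=43$ constructed in~\cite{jo96}. For every $\epsilon>0$ we find metrics with holonomy $G_2$ on $M$ for which
$$
M=U_\alpha\cup U_\beta\cup U_\gamma,\qquad \mathrm{vol}(U_\sigma)>(1-\epsilon)\,\mathrm{vol}(M),
$$
where each $U_\sigma$ is open and is a smooth fibre bundle whose fibres are embedded associative $3$--tori (Theorem~\ref{main}). In particular, every point of $M$ lies on an associative. Moreover, $M$ has a free quotient with $b^3=16$ on which these structures form an {\em open} subset of the moduli space (Theorem~\ref{open}). No torsion--free perturbation of small size makes the tori rigid.

\bigskip

The idea comes from Gayet and Witt~\cite{gw}. They showed that tying the boundary of an associative to a coassociative $X$ gives an elliptic problem whose index is computed on the boundary and need not vanish. We take for $X$ the fixed point set of an involution $\tau$ which reverses the $3$--form, and consider a closed associative $Y$ with $\tau(Y)=Y$. Cutting $Y$ open at the fixed points produces their boundary problem. If the fixed surfaces $\Sigma_j\subset Y$ are two--sided, of genus $g_j$, the invariant deformations have index
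$$
\ind(\tau,Y)=\sum_j\Big(\int_{\Sigma_j}c_1(\nu_X)+1-g_j\Big)+\frac{n_+-n_-}{2}.
$$
Here $n_+$ counts the points where $Y$ meets $X$ transversally, and $n_-$ counts the isolated fixed points of $M$ which lie on $Y$. A torus with $n_+=8$ has index $4$, exactly the dimension needed for a fibration.

\bigskip

We do not construct singular fibres, so the strong form of Acharya's proposal remains open. We also say nothing about the structures on $M$ which lack our symmetries. No novelty is claimed for the index formula as such, since it can also be extracted from Freed's Lefschetz formula for orientation--reversing involutions~\cite{fr}. An associative with boundary and positive index in a Joyce manifold already appears in~\cite{gw}. For the metrics we rely on Joyce's construction and Platt's estimates~\cite{pl}, which Dwivedi, Platt and Walpuski~\cite{dpw} used to find associatives near the exceptional set. Our reference for boundary problems is~\cite{bw}.

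\section{Real structures}
We begin by fixing conventions (cf.~\cite{hl} and~\cite{jo00}).

\subsection{Linear algebra}
The $3$--form
$$
\varphi_0=e^{123}+e^{145}+e^{167}+e^{246}-e^{257}-e^{347}-e^{356}
$$
on $\R^7$ has stabiliser $G_2$. It determines the metric, the orientation, the $4$--form $\psi_0=\star\varphi_0$, and a cross product with $\langle u\times v,w\rangle=\varphi_0(u,v,w)$. An oriented $3$--plane $E$ is {\em associative} if $\varphi_0$ restricts to its volume form, and $E^\perp$ is then {\em coassociative}. The plane with basis $u,v,w$ is associative for one of its orientations if and only if $\psi_0(u,v,w,\cdot)=0$. If $E$ is associative, $u,v\in E$ and $s\in E^\perp$, then $u\times s\in E^\perp$ and
\begin{equation}\label{cliff}
u\times(v\times s)=-\langle u,v\rangle s-(u\times v)\times s.
\end{equation}

\begin{lem}\label{linear}
Let $A$ be a linear involution with $A^*\varphi_0=-\varphi_0$. Then $A$ is an orientation--reversing isometry, $A^*\psi_0=\psi_0$ and $A(u\times v)=-Au\times Av$. Either $A=-\Id$, or the $(-1)$--eigenspace of $A$ is associative and the $(+1)$--eigenspace is coassociative.
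\end{lem}
\begin{prf}
We have $-A\in G_2$. An involution in $G_2$ other than the identity is conjugate to $\mathrm{diag}(1,1,1,-1,-1,-1,-1)$, cf.~\cite{jo00}, Section 10.8.
\end{prf}

\subsection{Real $G_2$--manifolds}
A {\em $G_2$--structure} on a $7$--manifold $M$ is a $3$--form $\varphi$ which is pointwise equivalent to $\varphi_0$. It is {\em torsion--free} if $\varphi$ and $\psi=\star\varphi$ are closed. A compact torsion--free $G_2$--manifold has holonomy exactly $G_2$ if and only if its fundamental group is finite.

\begin{definition}
{\rm A {\em real structure} on $(M,\varphi)$ is an involution $\tau$ with $\tau^*\varphi=-\varphi$. A closed associative $Y\subset M$ is {\em real} if $\tau(Y)=Y$.}
\end{definition}

By Lemma~\ref{linear}, the fixed point set of $\tau$ consists of a coassociative $X$ and of isolated points.

\section{The geometry of the deformation problem}
In this section and the next, $\varphi$ is torsion--free and $\nu$ denotes the normal bundle of a compact associative $Y$.

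\subsection{The closed case}
\begin{thm}{\rm(\cite{mc})}
The linearisation of the associative condition at $Y$ is the Dirac operator $\D=\sum e_j\times\nabla_{e_j}$ on sections of $\nu$, where $e_1,e_2,e_3$ is a local orthonormal frame of $Y$. It is elliptic and formally self--adjoint.
\end{thm}

Suppose that $Y$ is real. Then $\tau$ acts on sections of $\nu$, and $\D\tau=-\tau\D$ by Lemma~\ref{linear}. Hence $\D$ restricts to an operator $\D^+$ from invariant to anti--invariant sections. This operator governs the real deformations of $Y$, and we write $\ind(\tau,Y)$ for its index.

\bigskip

Since $\tau$ reverses the orientation of $Y$, a fixed point $p\in Y$ is of one of three types.
\begin{enumerate}
\item The point lies on a fixed surface $F\subset Y\cap X$. Then $T_pX=T_pF\oplus\nu_X$, where $\nu_X\subset\nu$ is the $(+1)$--eigenbundle, of rank two. If $u$ is a unit normal of $F$ in $Y$ and $s\in\nu_X$, then $\tau(u\times s)=u\times s$. So $\nu_X$ is stable under $u\times$.
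\item The point is isolated in $Y$ and $\tau=\Id$ on $\nu_p$. Then $Y$ meets $X$ transversally at $p$. Let $n_+$ be the number of these points.
\item We have $d\tau_p=-\Id$. Let $n_-$ be the number of these points.
\end{enumerate}

\subsection{Associatives with boundary}
Now let $Y$ have a boundary, with inward unit normal $u$. The map $J=u\times$ is a complex structure on $T\partial Y$ and on $\nu_{|\partial Y}$.

\begin{thm}\label{gw}{\rm(\cite{gw})}
Let $V\subset\nu_{|\partial Y}$ be a $J$--stable subbundle of real rank two. Then $V^\perp$ is $J$--stable, $c_1(V^\perp)=-c_1(V)-c_1(T\partial Y)$, and the cross product with a non--zero vector tangent to $\partial Y$ exchanges $V$ and $V^\perp$. The condition $s_{|\partial Y}\in V$ is a local elliptic boundary condition for $\D$, with index
$$
\int_{\partial Y}c_1(V)+\half\chi(\partial Y).
$$
\end{thm}

In~\cite{gw} the bundle $V$ comes from a coassociative containing $\partial Y$, but the proof uses only that $V$ is $J$--stable. Replacing $u$ by $-u$ reverses both $J$ and the orientation of $\partial Y$, so it does not change $\int c_1(V)$.

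We also need a fact from their proof. At a unit covector $\xi$ of $\partial Y$, the symbol of the tangential part of $\D$ is a hermitian involution $r(\xi)$ of $\nu\otimes\C$ which exchanges $V\otimes\C$ and $V^\perp\otimes\C$. The symbols of the Calder\'on projectors for the two sides of $\partial Y$ project onto its two eigenspaces.

\begin{lem}\label{ball}
Let $Y$ be the unit ball in an associative plane $E\subset\R^7$. Let $a\in E^\perp$ be a unit vector and $V=\langle a,u\times a\rangle$. With this boundary condition $\D$ is onto, and its kernel is $\R a$.
\end{lem}
\begin{prf}
Write a section as $s=fa+A\times a$, with a function $f$ and a vector field $A$ on $Y$. By~(\ref{cliff}),
$$
\D s=-(\mathrm{div}\,A)\,a+(\nabla f-\mathrm{curl}\,A)\times a.
$$
The boundary condition says that $A$ is normal to $\partial Y$. If $\D s=0$, Stokes' theorem gives $\int|\nabla f|^2=\int\langle\nabla f,\mathrm{curl}\,A\rangle=0$. So $f$ is constant, and $A$ is the gradient of a harmonic function which is constant on $\partial Y$. Hence $A=0$. As $V$ is trivial, the index is $1$ by Theorem~\ref{gw}, and the cokernel vanishes.
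\end{prf}

\section{Cutting and index}
Let $Y$ be a real associative, and let $\Sigma\to F$ be the double cover of its fixed surface by unit normals $u$. We orient $\Sigma$ and $\nu_X$ by $u\times$.

\begin{thm}\label{index}
We have
$$
\ind(\tau,Y)=\frac12\Big(\int_\Sigma c_1(\nu_X)+\half\chi(\Sigma)\Big)+\frac{n_+-n_-}{2}.
$$
\end{thm}
A two--sided component of $F$ appears twice in $\Sigma$, with equal contributions. This gives the formula in the introduction.

\begin{prf}
Let $B$ be a union of small geodesic balls about the isolated fixed points, and let $Y'$ be the closure of $Y\setminus B$. On each ball choose a radially parallel unit section $a$ of $\nu$, and put $V=\langle a,u\times a\rangle$ on its boundary. We have $\tau a=\pm a$, according to the type of the centre, so $V$ is $\tau$--invariant. Let $P$ and $P^\perp$ be the projections onto $V$ and $V^\perp$.

For $\theta\in[0,1]$, consider pairs of sections $s'$ on $Y'$ and $s''$ on $B$ such that
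$$
Ps'=\theta Ps'',\qquad P^\perp s''=\theta P^\perp s'\qquad\mbox{on }\partial B.
$$
These conditions are $\tau$--invariant, and they are elliptic for $\D$. Indeed, on the symbol level the Cauchy data are $s''=z+rz$ and $s'=z'-rz'$ with $z,z'\in V\otimes\C$. The conditions read $z'=\theta z$ and $rz=-\theta rz'$, which force $z=z'=0$. So the index on invariant sections is independent of $\theta$. For $\theta=1$ it is $\ind(\tau,Y)$. For $\theta=0$ the problem splits into the condition $s''\in V$ on $B$ and the condition $s'\in V^\perp$ on $Y'$.

\bigskip

By rescaling, the problem on each ball is equivariantly homotopic to that of Lemma~\ref{ball}. Its invariant part has index $1$ if $\tau a=a$, and index $0$ if $\tau a=-a$. So $B$ contributes $n_+$.

\bigskip

Next cut $Y'$ along $F$. The result $\widehat Y$ has boundary $\Sigma\cup\partial B$, and $\tau$ acts freely on it. An invariant section on $\widehat Y$ takes values $s$ and $\tau s$ at the two points above a point of $F$. It therefore comes from $Y'$ exactly when its values on $\Sigma$ lie in $\nu_X$. Since $V$ is trivial, $V^\perp$ has degree $-2$ on each sphere. By Theorem~\ref{gw}, the boundary problem on all sections over $\widehat Y$ has index
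\begin{equation}\label{total}
\int_\Sigma c_1(\nu_X)+\half\chi(\Sigma)-(n_++n_-).
\end{equation}
Its invariant and anti--invariant parts are boundary problems on $\widehat Y/\tau$, which differ by twisting with a flat real line bundle $\ell$. The complexification of $\ell\oplus\ell$ has vanishing first Chern class, so it is trivial over a $3$--manifold. The two parts thus have the same index, namely half of~(\ref{total}). Adding $n_+$ proves the theorem.
\end{prf}

\begin{cor}\label{torus}
Let $T$ be a $3$--torus. Give $T\times\R^4$ a $G_2$--structure with constant coefficients for which $\tau(x,y)=(-x,y)$ is a real structure. Then the Dirac operator of $T\times\{0\}$ maps the even sections which vanish at $0$ isomorphically onto the odd sections.
\end{cor}
\begin{prf}
Here $F=\emptyset$, $n_+=8$ and $n_-=0$, so $\D^+$ has index $4$. Since $\D^2$ is the flat Laplacian, the kernel consists of the constants and has dimension $4$. Hence $\D^+$ is onto.
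\end{prf}

\begin{rmk}
The corollary can also be checked with Fourier series. The four obstructions of the torus are still present, but they are even, whereas the error terms of a real deformation problem are odd.
\end{rmk}

\section{Families of associative tori}
We need a form of the implicit function theorem which is uniform when the torus is long compared with the curvature scale. Let $T_L=\R^3/L\Z^3$ with $L\geq1$, let $N$ be a $4$--manifold, and put $\tau(x,y)=(-x,y)$ on $T_L\times N$. Fix $0<a\leq1/16$. H\"older seminorms are taken over pairs of points at distance at most $1$, and $\|\cdot\|_{k,a}$ is the $C^{k,a}$--norm on $T_L$.

\begin{definition}\label{model}
{\rm A {\em model} is a $G_2$--structure $\varphi^0$ on $T_L\times N$ which is invariant under the translations of $T_L$ and satisfies $\tau^*\varphi^0=-\varphi^0$. It induces a metric on $N$. The model is {\em $K$--bounded} over an open set $N_1\subset N$ if the following hold.
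\begin{enumerate}
\item About each point of $N_1$, normal coordinates exist on the unit ball $B\subset\R^4$. The transition maps have $C^3$--norm at most $K$.
\item In each such chart, $\varphi^0$ has $C^4$--norm at most $K$, and its metric lies between $K^{-1}$ and $K$ times the euclidean one.
\end{enumerate}
A smooth $G_2$--structure $\varphi$ is {\em admissible} if $\tau^*\varphi=-\varphi$ and $\|\varphi-\varphi^0\|_{C^{1,a}}\leq KL^{-5/2}$ in each of these charts.}
\end{definition}

In this section, $C$ denotes constants depending only on $K$ and $a$, and $L$ is large in terms of $K$ and $a$. We first work in one chart.

\begin{prp}\label{local}
Let $\varphi$ be admissible. For each $w\in B$ with $|w|\leq1/2$ there is exactly one map $u_w:T_L\to B$ with $u_w(0)=w$ and $\|u_w-w\|_{1,a}\leq L^{-5/4}$ whose graph is associative. It is even, it depends smoothly on $(x,w)$, and
\begin{equation}\label{small}
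\|u_w-w\|_{1,a}\leq CL^{-23/16},\qquad|\partial_wu_w-\Id|\leq CL^{-3/16}.
\end{equation}
\end{prp}
\begin{prf}
For $u:T_L\to B$ put $U_j=\partial/\partial x_j+\partial_ju$ and
$$
\mathcal F(u)=\psi(U_1,U_2,U_3,\cdot)_{|\R^4},
$$
evaluated at $(x,u(x))$. The covector $\psi(U_1,U_2,U_3,\cdot)$ vanishes on the tangent plane of the graph, which is complementary to $\R^4$. So the graph is associative if and only if $\mathcal F(u)=0$. If $u$ is even, then $U_j(-x)=-d\tau\,U_j(x)$. As $\tau^*\psi=\psi$, it follows that $\mathcal F(u)$ is odd.

\bigskip

Write $\mathcal F(u)=f^0(u,\nabla u)+f^1(x,u,\nabla u)$, where $f^0$ is the contribution of the model. Both terms are polynomial in $\nabla u$. The coefficients of $f^0$ are bounded in $C^3$, and those of $f^1$ are at most $CL^{-5/2}$ in $C^{1,a}$.

The reflection of $T_L$ in any of its points is a real structure for $\varphi^0$. By Lemma~\ref{linear}, all slices $T_L\times\{y\}$ are therefore associative for $\varphi^0$. Thus $f^0(y,0)=0$ for all $y$, and the linearisation $\D_w$ of $f^0$ at the constant map $w$ has no term of order zero. Up to an invertible constant matrix, $\D_w$ is the Dirac operator of the constant structure $\varphi^0(w)$. Differentiating $f^0$ and $f^1$, we find
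\begin{equation}\label{lin}
\|\mathcal F(w)\|_{0,a}\leq CL^{-5/2},\qquad\|\mathcal F'(u)v-\D_wv\|_{0,a}\leq CL^{-5/4}\|v\|_{1,a}
\end{equation}
whenever $\|u-w\|_{1,a}\leq L^{-5/4}$.

The forms $\varphi^0(w)$ range over a compact set, and the kernel of $\D_w$ consists of the constants. So on the unit torus the Schauder estimate $\|v\|_{C^{1,a}}\leq C\|\D_wv\|_{C^{0,a}}$ holds uniformly for $v(0)=0$. Rescaling costs a factor $L^{1+a}$, whence
\begin{equation}\label{inv}
\|v\|_{1,a}\leq CL^{17/16}\|\D_wv\|_{0,a}\qquad\mbox{if }v(0)=0.
\end{equation}

By Corollary~\ref{torus}, the map $v\mapsto v-\D_w^{-1}\mathcal F(w+v)$ is defined on even maps with $v(0)=0$. By~(\ref{lin}) and~(\ref{inv}), it has Lipschitz constant $CL^{-3/16}$ on the ball of radius $L^{-5/4}$, and it moves the origin by at most $CL^{-23/16}$. Its fixed point gives $u_w$ and the first estimate in~(\ref{small}).

If $u$ and $u'$ are two solutions as in the statement, even or not, the same inequalities give $\|u-u'\|_{1,a}\leq CL^{-3/16}\|u-u'\|_{1,a}$. Hence $u=u'$.

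\bigskip

The operator $\mathcal F'(u_w)$ is elliptic, and it maps the even sections vanishing at $0$ isomorphically onto the odd sections. Smoothness thus follows from elliptic regularity and the implicit function theorem. The derivative of $u_w$ in a direction $e\in\R^4$ is $e+v$, where $v(0)=0$ and $\mathcal F'(u_w)(e+v)=0$. Since $\D_we=0$, we get $\|v\|_{1,a}\leq CL^{-3/16}(|e|+\|v\|_{1,a})$. This proves the second estimate.
\end{prf}

\begin{thm}\label{fibre}
Let $\varphi^0$ be $K$--bounded over $N_1$, let $\varphi$ be admissible, and let $N_2$ be an open set whose $1$--neighbourhood lies in $N_1$. For $L$ large in terms of $K$ and $a$, there is an open embedding
$$
\Psi:T_L\times N_1\to T_L\times N,\qquad\Psi(x,w)=\big(x,u_w(x)\big),
$$
with the following properties.
\begin{enumerate}
\item Each leaf $Y_w=\Psi(T_L\times\{w\})$ is associative and lies within distance $CL^{-23/16}$ of $T_L\times\{w\}$.
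\item The image of $\Psi$ contains $T_L\times N_2$.
\item Let $g$ be the product of an isometry of $T_L$ and an isometry of $N$ preserving $N_1$ and $N_2$. If $g^*\varphi=\varphi$, then $g$ permutes the leaves which meet $T_L\times N_2$.
\end{enumerate}
\end{thm}
\begin{prf}
A change of chart alters $\|u-u(0)\|_{1,a}$ by a bounded factor. The bound $CL^{-23/16}$ is much smaller than the radius of uniqueness $L^{-5/4}$, so $u_w$ does not depend on the chart. This defines $\Psi$ and proves 1.

By~(\ref{small}), $\Psi$ is a local diffeomorphism. If $u_w(x)=u_{w'}(x)$, then $w$ and $w'$ lie in a small ball of one chart. There $\partial_wu_w$ is close to the identity, so $w=w'$.

Given $(x,y)\in T_L\times N_2$, use the chart centred at $y$. The map $w\mapsto w-u_w(x)$ is a contraction of the ball $|w|\leq1/4$, and its fixed point satisfies $u_w(x)=0$. This proves 2.

Finally, let $Y_w$ meet $T_L\times N_2$. Isometries preserve normal coordinates, so $g(Y_w)$ is the associative graph of a map $u'$ with $\|u'-u'(0)\|_{1,a}\leq CL^{-23/16}$. It meets $T_L\times N_2$, hence $u'(0)\in N_1$. By uniqueness it is the leaf through $(0,u'(0))$.
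\end{prf}

\section{Examples}\label{examples}
We now construct the fibrations on Joyce's manifold. Throughout, $\sigma$ denotes one of the three involutions $\alpha,\beta,\gamma$ below.

\bigskip

\textbf{The orbifold.} Let $\Gamma_0$ be the group acting on $T^7=\R^7/\Z^7$ generated by
$$
\begin{array}{lcl}
\alpha(x)&=&(x_1,x_2,x_3,-x_4,-x_5,-x_6,-x_7),\\
\beta(x)&=&(x_1,-x_2,-x_3,x_4,x_5,\half-x_6,-x_7),\\
\gamma(x)&=&(-x_1,x_2,-x_3,x_4,\half-x_5,x_6,\half-x_7),
\end{array}
$$
as in~\cite{jo00}, Section 12.2. Let $\Gamma$ be generated by $\Gamma_0$ and the translations
$$
\lambda(x)=x+\half(1,0,1,0,1,1,0),\qquad\mu(x)=x+\half(0,1,1,1,1,0,1).
$$
Then $\Gamma\cong\Z_2^5$ preserves $\varphi_0$. The involution $\iota(x)=-x+\half e_3$ commutes with $\Gamma$ and reverses $\varphi_0$. The coset $\iota\Gamma$ contains
$$
\begin{array}{lclcl}
\tau_\alpha&=&\iota\alpha&:&x\mapsto(-x_1,-x_2,\half-x_3,x_4,x_5,x_6,x_7),\\
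\tau_\beta&=&\iota\beta\lambda&:&x\mapsto(\half-x_1,x_2,x_3,-x_4,\half-x_5,x_6,x_7),\\
\tau_\gamma&=&\iota\gamma\mu&:&x\mapsto(x_1,\half-x_2,x_3,\half-x_4,x_5,-x_6,x_7).
\end{array}
$$
Write $T^7=T_\sigma\times T_\sigma^\perp$, where $T_\sigma$ is the $3$--torus of the coordinates which $\sigma$ leaves unchanged. With a suitable origin in $T_\sigma$, we have $\tau_\sigma(x,y)=(-x,y)$.

\begin{lem}\label{group}
The only non--trivial elements of $\Gamma$ with fixed points are $\alpha$, $\beta$ and $\gamma$. Their fixed point sets are disjoint. Each $\Fix(\sigma)$ consists of sixteen $3$--tori, which $\Gamma/\langle\sigma\rangle$ permutes simply transitively.
\end{lem}
\begin{prf}
An element has the form $x\mapsto Ax+s/2$ with $A$ diagonal and $s\in\Z_2^7$, and the vectors $s$ add under composition. It has a fixed point if and only if $s$ vanishes on the coordinates where $A=+1$. For each non--trivial $g\in\Gamma_0$ we list these coordinates and the restrictions of the relevant vectors to them.
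$$
\begin{array}{c|c|c|ccc}
g&\mbox{coordinates}&s(g)&s(\lambda)&s(\mu)&s(\lambda\mu)\\ \hline
\alpha&123&000&101&011&110\\
\beta&145&000&101&011&110\\
\gamma&246&000&001&110&111\\
\alpha\beta&167&010&110&001&111\\
\alpha\gamma&257&011&010&111&101\\
\beta\gamma&347&001&100&111&011\\
\alpha\beta\gamma&356&011&111&110&001
\end{array}
$$
In no row does $s(g)$ equal one of the last three entries. This proves the first claim. The second follows, since a common fixed point of two generators is fixed by their product.

On $\Fix(\sigma)$ each of the four coordinates of $T_\sigma^\perp$ takes two values. The other four generators, in the order $\alpha,\beta,\gamma,\lambda,\mu$, exchange these values according to the patterns
$$
\begin{array}{ll}
\sigma=\alpha:&0010,\ 0101,\ 0110,\ 1101,\\
\sigma=\beta:&0010,\ 0001,\ 0110,\ 1101,\\
\sigma=\gamma:&0011,\ 0001,\ 1110,\ 0111.
\end{array}
$$
Each row is a basis of $\Z_2^4$.
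\end{prf}

Let $Z_\sigma\subset T_\sigma^\perp$ be the set of points fixed by some element of $\Gamma_0\setminus\langle\sigma\rangle$. It is a $\Gamma$--invariant union of $2$--tori, and $T_\sigma\times Z_\sigma$ contains the fixed point sets of the other two generators.

\begin{lem}\label{cover}
The three open sets $T_\sigma\times(T_\sigma^\perp\setminus Z_\sigma)$ cover $T^7$, and the one indexed by $\sigma$ contains $\Fix(\sigma)$.
\end{lem}
\begin{prf}
Put $P=\{0,\frac12\}$ and $Q=\{\frac14,\frac34\}$. The fixed point criterion of the previous proof, applied to $T_\sigma^\perp$, gives
$$
\begin{array}{lcl}
Z_\alpha&=&\{x_6\in Q,\ x_7\in P\}\cup\{x_5,x_7\in Q\},\\
Z_\beta&=&\{x_6,x_7\in P\}\cup\{x_3\in P,\ x_7\in Q\},\\
Z_\gamma&=&\{x_5,x_7\in P\}\cup\{x_3,x_7\in P\}\cup\{x_3,x_5\in P\}.
\end{array}
$$
A point satisfying the first condition of $Z_\alpha$ satisfies neither condition of $Z_\beta$. A point satisfying the second satisfies no condition of $Z_\gamma$. This proves that the sets cover. The first condition holds on $\Fix(\beta)$ and the second on $\Fix(\gamma)$. Neither holds on $\Fix(\alpha)$, where $x_6,x_7\in P$.
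\end{prf}

\textbf{The resolution.} Near one torus of $\Fix(\sigma)$, identify $T^7/\langle\sigma\rangle$ with a neighbourhood of the singular set in $T_\sigma\times\C^2/\{\pm1\}$, so that
$$
\varphi_0=\mathrm{vol}_{T_\sigma}+\sum_j\theta^j\wedge\omega_j.
$$
Here $\theta^j$ is a constant orthonormal coframe of $T_\sigma$, and $\omega_j$ is the flat hyperk\"ahler triple.

Blow up the origin of $\C^2/\{\pm1\}$. The blow--up carries the Eguchi--Hanson metrics, which are isometric to $t^2$ times a fixed one. We normalise the fixed one to have injectivity radius greater than $2$. Away from the exceptional sphere, their hyperk\"ahler triples are $\omega_j+d\vartheta^t_j$, where
\begin{equation}\label{decay}
|\nabla^k\vartheta_j^t|\leq C_k\,t^4r^{-3-k}\qquad\mbox{for }r\geq t.
\end{equation}
Replace $\omega_j$ by $\omega_j+d(\chi\vartheta_j^t)$, where $\chi(r)$ is a fixed cut--off function with small support, equal to $1$ near $r=0$. By Lemma~\ref{group}, the group $\Gamma$ transports this modification consistently to the other fifteen tori.

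Doing this for all three $\sigma$ gives Joyce's resolution $M\to T^7/\Gamma_0$ together with closed $G_2$--structures $\widetilde\varphi_t$. The manifold $M$ is simply--connected, with $b^2=12$ and $b^3=43$. By construction $\widetilde\varphi_t$ is invariant under $\Gamma/\Gamma_0\cong\Z_2^2$. The modification along $\Fix(\sigma)$ is reversed by $\tau_\sigma$, and hence by all of $\iota\Gamma=\tau_\sigma\Gamma$. So each $\tau_\sigma$ lifts to a real structure on $(M,\widetilde\varphi_t)$.

\bigskip

\textbf{The torsion--free structure.} Let $\widetilde g_t$ be the metric of $\widetilde\varphi_t$. We use Platt's sharpening of Joyce's existence theorem, in the rescaled form given in Section 2 of~\cite{dpw}.

\begin{thm}\label{platt}{\rm(\cite{jo96},~\cite{pl},~\cite{dpw})}
Fix a small $a>0$. For all sufficiently small $t$ there is a torsion--free $G_2$--structure $\varphi_t=\widetilde\varphi_t+d\eta_t$ on $M$ with
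$$
\|t^{-3}(\varphi_t-\widetilde\varphi_t)\|_{C^{1,a}}\leq Ct^{5/2},
$$
where the norm is taken with respect to $t^{-2}\widetilde g_t$.
\end{thm}

As in~\cite{jo00}, Section 12.6, the structure $\varphi_t$ inherits the symmetries of the gluing data. We recall why. The form $\eta_t$ solves Joyce's equation
$$
\Delta\eta=d^*\zeta+d^*(f\zeta)+\star dR(d\eta),
$$
cf.~\cite{jo00}, Section 10.3. Here $\zeta$ is a $3$--form of size $O(t^4)$ determined by the gluing data, and $f$ is a constant multiple of $\langle d\eta,\widetilde\varphi_t\rangle$. The pointwise remainder satisfies $|R(\xi)-R(\xi')|\leq C(|\xi|+|\xi'|)|\xi-\xi'|$. Subtracting the equations for two solutions and integrating against $\eta-\eta'$ gives
$$
\|d\eta-d\eta'\|_{L^2}^2\leq C\big(\|\zeta\|_{C^0}+\|d\eta\|_{C^0}+\|d\eta'\|_{C^0}\big)\|d\eta-d\eta'\|_{L^2}^2.
$$
So $d\eta$ is unique among small solutions. The equation is preserved by $\eta\mapsto g^*\eta$ for $g\in\Gamma$, and by $\eta\mapsto-\tau_\sigma^*\eta$. Hence $\varphi_t$ is $\Gamma$--invariant and $\tau_\sigma^*\varphi_t=-\varphi_t$.

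\bigskip

\textbf{The fibrations.} We can now prove our main result.

\begin{thm}\label{main}
Let $\epsilon>0$, and let $t$ be sufficiently small. Let $\varphi$ be $\varphi_t$, or any smooth $G_2$--structure on $M$ which is sufficiently $C^{1,a}$--close to $\varphi_t$ and is reversed by $\tau_\alpha$, $\tau_\beta$ and $\tau_\gamma$. Then $M$ is the union of three open sets $U_\alpha$, $U_\beta$ and $U_\gamma$ such that
\begin{enumerate}
\item each $U_\sigma$ is a smooth fibre bundle over a $4$--manifold, whose fibres are embedded associative $3$--tori;
\item $\mathrm{vol}(U_\sigma)>(1-\epsilon)\,\mathrm{vol}(M)$.
\end{enumerate}
If $\varphi$ is torsion--free, its metric has holonomy $G_2$.
\end{thm}
\begin{prf}
Let $W_\sigma(\delta)\subset T_\sigma^\perp$ be the set of points at distance greater than $\delta$ from $Z_\sigma$. By Lemma~\ref{cover} we can choose $\delta$ so small that the sets $T_\sigma\times W_\sigma(3\delta)$ cover $T^7$ and contain the respective $\Fix(\sigma)$. We also require each of them to have volume greater than $1-\epsilon/2$. From now on, constants may depend on $\delta$.

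Fix $\sigma$. Let $K_\sigma$ be the Kummer surface obtained by blowing up the singular points of $T_\sigma^\perp/\langle\sigma\rangle$. Let $N\supset N_1\supset N_2$ be the open sets of $K_\sigma$ lying over $W_\sigma(\delta)$, $W_\sigma(2\delta)$ and $W_\sigma(3\delta)$. The group $G=\Gamma_0/\langle\sigma\rangle$ acts on $T_\sigma\times N$ by product maps. By the definition of $Z_\sigma$, it acts freely on the closure of $N$. The quotient $(T_\sigma\times N)/G$ is an open subset of $M$, and we pull $\varphi$ back to $T_\sigma\times N$.

\bigskip

Performing only the modification along $\Fix(\sigma)$ gives a $G_2$--structure $\varphi_{\sigma,t}$ on $T_\sigma\times K_\sigma$. It is invariant under $G$ and under the translations of $T_\sigma$, and it is reversed by $\tau_\sigma$. Rescale lengths by $L=1/t$, so that $T_\sigma$ becomes $T_L$. Then $\varphi^0=t^{-3}\varphi_{\sigma,t}$ is a model in the sense of Definition~\ref{model}.

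Near each exceptional sphere, $\varphi^0$ is the product structure of the fixed Eguchi--Hanson metric, which has bounded geometry. Elsewhere it differs from a flat structure by $O(t^4)$ in every $C^k$. The boundaries of $N$, $N_1$ and $N_2$ are at rescaled distances of order $\delta/t$ from each other. So the model is $K$--bounded over $N_1$ with $K$ independent of $t$, and $N_1$ contains the $1$--neighbourhood of $N_2$.

The fixed point sets of the other two generators lie at distance at least $\delta$ from $T_\sigma\times W_\sigma(\delta)$. By~(\ref{decay}), $t^{-3}\widetilde\varphi_t-\varphi^0$ is therefore $O(t^4)$ in every $C^k$ on $T_L\times N$. By Theorem~\ref{platt}, the structure $t^{-3}\varphi$ is admissible, after enlarging $K$ independently of $t$.

\bigskip

For small $t$ we may thus apply Theorem~\ref{fibre}. Let $B_\sigma\subset N_1$ be the open set of those $w$ whose leaf meets $T_L\times N_2$. The group $G$ permutes these leaves. A non--trivial element of $G$ moves every point of $N$ by a rescaled distance at least $c/t$, with $c>0$ independent of $t$. So it preserves no leaf, and the induced action on $B_\sigma$ is free. Consequently
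$$
U_\sigma=\Psi(T_L\times B_\sigma)/G\longrightarrow B_\sigma/G
$$
is a smooth bundle of embedded associative tori in $M$.

The set $U_\sigma$ contains the whole preimage in $M$ of $\big(T_\sigma\times W_\sigma(3\delta)\big)/\Gamma_0$. Hence the three sets cover $M$. As $t\to0$, the volumes of this preimage and of $M$ converge to their flat values, which proves 2. The last assertion holds because $M$ is simply--connected.
\end{prf}

\begin{rmk}
One smooth bundle cannot cover all of $M$. Suppose that $\pi:M\to B$ were a $T^3$--bundle with associative fibres. Then $B$ is simply--connected. Since $b^1(M)=0$, transgression gives a non--zero class in $H^2(B,\R)$ which $\pi^*$ kills. By Poincar\'e duality, $\pi^*$ also kills $H^4(B,\R)$. But $\int_M\pi^*\mathrm{vol}_B\wedge\varphi\neq0$, as the fibres are calibrated. So one needs either several families, as above, or singular fibres.
\end{rmk}

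\section{An open set of moduli}
A symmetry is usually lost when a $G_2$--structure is deformed. We finish by showing that ours cannot be lost on a suitable quotient.

By Lemma~\ref{group}, $\Gamma/\Gamma_0$ acts freely on $M$. The quotient $M'$ is a resolution of $T^7/\Gamma$, whose singular set consists of three $3$--tori. It has fundamental group $\Z_2^2$ and third Betti number $7+3\cdot3=16$. The structure $\varphi_t$ descends to $M'$ and has holonomy $G_2$ there. All three $\tau_\sigma$ induce the same real structure $\tau$ on $M'$.

\begin{lem}\label{minus}
The involution $\tau$ acts on $H^3(M',\R)$ as $-\Id$.
\end{lem}
\begin{prf}
Let $S\subset T^7/\Gamma$ be the singular set and $E\subset M'$ its preimage. There is a $\tau$--equivariant exact sequence
$$
H^3(T^7/\Gamma)\to H^3(M')\oplus H^3(S)\to H^3(E).
$$
Since $\iota$ has linear part $-\Id$, it acts as $-\Id$ on the first group. Each component of $E$ is a product $T_\sigma\times S^2$, on which $\tau$ acts through $\tau_\sigma(x,y)=(-x,y)$. So $\tau$ also acts as $-\Id$ on $H^3(T_\sigma)\oplus\big(H^1(T_\sigma)\otimes H^2(S^2)\big)$, and hence on the last group. The middle group therefore has no non--zero invariant element.
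\end{prf}

\begin{thm}\label{open}
The $16$--dimensional moduli space of torsion--free $G_2$--structures on $M'$ contains a non--empty open set with the following property. Every structure in it has holonomy $G_2$, and its pull--back to $M$ satisfies the conclusions of Theorem~\ref{main}. In particular, every point of $M'$ lies on an immersed associative torus which moves in a four--dimensional family.
\end{thm}
\begin{prf}
Fix $t$ as in Theorem~\ref{main}. Let $\mathcal S$ be the set of torsion--free structures $\varphi$ in a small $C^{1,a}$--ball about $\varphi_t$ which satisfy $\pi_7(d^*\varphi)=0$. Here the norm, $d^*$ and the projection $\pi_7$ of $2$--forms onto their $7$--dimensional component are those of $\varphi_t$. By Joyce's slice theorem (\cite{jo00}, Section 10.4), $\mathcal S$ parametrises a neighbourhood of $\varphi_t$ in the moduli space. Moreover, $\varphi\mapsto[\varphi]$ maps $\mathcal S$ bijectively onto a neighbourhood of $[\varphi_t]$ in $H^3(M',\R)$.

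The involution $\tau$ is an isometry of $\varphi_t$ and commutes with $\pi_7$. So $\varphi\mapsto-\tau^*\varphi$ preserves $\mathcal S$. By Lemma~\ref{minus} it also preserves cohomology classes. Hence $\tau^*\varphi=-\varphi$ for every $\varphi\in\mathcal S$.

The pull--back of $\varphi$ to $M$ is then reversed by each of the lifts $\tau_\alpha$, $\tau_\beta$ and $\tau_\gamma$ of $\tau$. If the ball is small enough, Theorem~\ref{main} applies. The holonomy is $G_2$ because $\pi_1(M')$ is finite.
\end{prf}

\begin{rmk}
This is consistent with the transversality conjecture in~\cite{jo18}, which perturbs the $4$--form among all closed forms. The theorem shows that such perturbations are needed. On $M'$, a generic torsion--free structure near $\varphi_t$ still has uncountably many associatives in a single homology class.
\end{rmk}

\end{document}
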